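\documentclass[leqno,12pt]{article}
\usepackage{amssymb,amsfonts,amsmath,latexsym}

\newcommand{\bepr}{\noindent{\em Proof.} }
\newcommand{\enpr}{\hfill \rule{.5em}{.5em}\medskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Div}{{\rm Div}\,}
\newcommand{\Dm}{{\rm Dm}}

\newtheorem{defin}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rque}{Remark}[section]

\begin{document}

\title{Compensated Integrability on graphs; Application to Gromov's problem on geodesic nets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gromov conjectured that the number of balanced vertices of a planar geodesic net is bounded in terms of the number $b$ of unbalanced vertices and of their total imbalance $I$. We prove this in every dimension, integer multiplicities being allowed, with the bound $m^{Cm}$ where $m=b+I$. On a closed Riemannian manifold, the number of vertices of a stationary net is bounded in the same way by its length. No polynomial bound exists: we construct planar nets with $6j+2$ ends and at least $2^j$ balanced vertices.

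The upper bounds are obtained by pushing the stress tensor of the net forward to a plane, and applying Compensated Integrability with determinantal masses at every angular scale.
\end{abstract}

\paragraph{Notations}

The letters $C,c$ denote positive absolute constants, which may change from line to line. Any other dependence is shown by a subscript. The area of the parallelogram spanned by two vectors is $|u\wedge\tilde u|$. The Divergence of a tensor is taken row by row, and $\|\cdot\|_{\cal M}$ is the total mass of a measure.

Graphs are finite and may have loops or multiple edges. Each edge is identified with an interval of positive length, with parameter $s$. A dot stands for $d/ds$, and a prime for the derivative in a ``time'' variable $t$.

\section{Introduction and main results}

A {\em geodesic net} in a Riemannian manifold is a continuous map $\gamma$ from a graph into the manifold, which is a unit speed geodesic on every edge. Each half-edge at a vertex $X$ has a unit tangent vector pointing away from $X$. The sum $R(X)$ of these vectors is the {\em resultant}, and $X$ is {\em balanced} if $R(X)=0$. We set
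$$b=\hbox{number of unbalanced vertices},\qquad I=\sum_X|R(X)|,\qquad L=\hbox{total length}.$$
The number $I$ is the {\em total imbalance}. A vertex of degree one is an {\em end}. We do not require $\gamma$ to be injective. An edge with an integer multiplicity is represented by repeating it, and a crossing of edges may always be declared a (balanced) vertex.

The {\em opening} of a vertex is
$$w(X)=\max|u\wedge\tilde u|,$$
the maximum being taken over the pairs of unit tangent vectors at $X$. A balanced vertex with $w(X)=0$ is just a marked point on a geodesic. We call {\em node} a balanced vertex with $w(X)>0$. In an embedded net, the nodes are the balanced vertices of degree at least three.

Let $V(k)$ be the supremum of the number of nodes, over the nets embedded in the Euclidean plane that have at most $k$ ends and no other unbalanced vertex. The question whether $V(k)$ is finite goes back to Gromov \cite{Gro}. The survey of Nabutovsky and Parsch \cite{NP} records it as Gromov's conjecture, in the following form: {\em the number of nodes of a planar net is bounded in terms of $b$ and $I$}.

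Memarian \cite{Mem} obtained quadratic bounds in $k$ for nets whose balanced vertices all have degree three, or all have degree four. Parsch \cite{Par} proved that an embedded planar net with $b=3$ has at most one node. Allard and Almgren \cite{AA} showed that a stationary integral varifold of dimension one is locally a finite net, but their theorem does not bound the number of its vertices. To our knowledge, the general case has remained open. Our first result settles it.

\begin{thm}\label{th:main}
In a Euclidean space of any dimension, a geodesic net with at least one edge has at most $m^{Cm}$ nodes, where $m=b+I$. In particular $V(k)\le k^{Ck}$ for $k\ge2$.
\end{thm}

In a curved space the length enters the estimate, since a long geodesic may cross itself many times.

\begin{thm}\label{th:riem}
Let $M$ be a smooth closed Riemannian manifold. A geodesic net in $M$ has at most $m^{C_Mm}$ nodes, where $m=2+b+I+L$.
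\end{thm}

By \cite{AA}, the case $b=I=0$ bounds the number of singular points of a stationary integral $1$-varifold in $M$ in terms of its mass alone.

Arrangements of lines and honeycombs suggest that $V(k)$ might be of order $k^2$. This is far from the truth.

\begin{thm}\label{th:low}
For every $j\ge2$ there is a geodesic net embedded in the plane, with $6j+2$ ends, no other unbalanced vertex, and at least $2^j$ nodes. All its edges have multiplicity one.
\end{thm}

Thus, for $k$ large,
\begin{equation}\label{eq:encad}
ck\le\log V(k)\le Ck\log k.
\end{equation}

Finally we consider nets in a manifold with boundary. Such a net has {\em free boundary} if its interior vertices are balanced and the resultant at each boundary vertex is normal to the boundary. At a boundary vertex, the opening is computed after adding to the tangent vectors their mirror images in the boundary, and the vertex counts as a node if this opening is positive.

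\begin{thm}\label{th:bdry}
Consider a geodesic net of length $L$ with free boundary.
\begin{enumerate}
\item If it lies in a compact manifold $M$ whose double is a smooth Riemannian manifold (a hemisphere, for instance), it has at most $m^{C_Mm}$ nodes, where $m=2+L$.
\item If it lies in the closure of a bounded domain $U\subset\R^n$ of class $C^3$, then $\sum_Xw(X)\le C_UL^2$, the sum including the boundary vertices.
\end{enumerate}
\end{thm}

In the second case the number of nodes cannot be bounded, as the regular polygons inscribed in a disk show.

\paragraph{Discussion.}
A net carries a positive semi-definite stress tensor, whose Divergence is a finite measure. For such tensors Serre \cite{Ser_DPT} proved the inequality of {\em Compensated Integrability}. Its refinement by {\em determinantal masses} \cite{Ser_HS} detects the vertices of a tensor supported by a graph. Our method is taken from his treatment of bounded domains \cite{Ser_bdd}. There the tensor is pushed forward by a map, namely the reflection across the boundary. Positivity survives, and the Divergence changes by a term involving the second derivatives of the map. The inequality is applied to the new tensor, then optimised over a scaling parameter. For hard spheres, this bounds the sum of the velocity jumps.

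For a net, the same procedure bounds the sum of the openings. This does not count the nodes, because openings may be arbitrarily small. We therefore push forward by a shear that follows a bundle of almost parallel strands. The resulting bound is proportional to the spread of the bundle, however small this spread is. Since all edges have unit tension, the spread does not change at the vertices. It follows that a bundle of $N$ strands can be cut into polynomially many pieces, in each of which it falls apart into two independent bundles. An induction on $N$ concludes.

Induction over non-interacting groups is a classical way to count collisions of hard balls, see Vaserstein \cite{Vas}. The first uniform bound for that problem is due to Burago, Ferleger and Kononenko \cite{BFK}. The estimates of Burago and Ivanov \cite{BI} and of Burdzy \cite{Bur} for $N$ balls have the same shape as (\ref{eq:encad}). We use none of these results.

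\paragraph{Remarks.}
\begin{itemize}
\item The imbalance alone does not control the number of nodes. Two regular $N$-gons inscribed in the same circle have $I<4\pi$ and cross $2N$ times. Concerning $b$ alone, see the family of nets with $b=14$ described in \cite{NP}.
\item The multiplicities must be integers. With real weights there are stationary webs with infinitely many vertices \cite{AA}.
\item We do not know whether the factor $\log k$ can be removed from (\ref{eq:encad}), and we leave this as an {\bf Open Problem}.
\end{itemize}

\paragraph{Plan of the article.}
Section \ref{s:push} establishes the inequality for maps from a graph into the plane. Theorems \ref{th:main} and \ref{th:riem} are proved together in Section \ref{s:count}. Section \ref{s:low}, which is independent of the others, contains the proof of Theorem \ref{th:low}. Bounded domains are treated in Section \ref{s:bdry}. Two elementary lemmas are deferred to the Appendix.

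\section{Push-forward of graphs and determinantal masses}\label{s:push}

\subsection{The tensor of a graph}

Let $G$ be a graph and let $\zeta:G\to\R^n$ be continuous, of class $W^{2,1}$ on each edge. Its speed is arbitrary. For a half-edge $h$ at a vertex $X$, let $\zeta_h$ be the derivative of $\zeta$ at $X$ along $h$, directed away from $X$. Put
$$R_\zeta(X)=\sum_h\zeta_h,\qquad w_\zeta(X)=\max_{h,\tilde h}|\zeta_h\wedge\zeta_{\tilde h}|.$$
The formula
$$\langle A_\zeta,S\rangle=\int_G\dot\zeta^{\,T}S(\zeta)\,\dot\zeta\,ds,$$
where $S$ is a continuous matrix field, defines a compactly supported, symmetric, positive semi-definite tensor of measures. Integrating by parts on each edge, we find for every smooth vector field $Y$
\begin{equation}\label{eq:div}
\langle\Div A_\zeta,Y\rangle=-\int_G\dot\zeta\cdot\frac d{ds}Y(\zeta)\,ds=\int_G\ddot\zeta\cdot Y(\zeta)\,ds+\sum_XR_\zeta(X)\cdot Y(\zeta(X)).
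\end{equation}

If $\phi$ is a map of class $C^{1,1}$, then $A_{\phi\circ\zeta}$ is the push-forward $\phi_*A_\zeta$ of \cite[Section 2.1]{Ser_bdd}. Here $\phi$ need not be invertible. Since $R_{\phi\circ\zeta}={\rm d}\phi\,R_\zeta$, balanced vertices remain balanced.

\subsection{The planar inequality}

Let $A$ be a positive semi-definite tensor in $\R^2$. Suppose that near a point $P$ it is Divergence-free and homogeneous of degree $-1$ about $P$. Then it coincides near $P$ with the cofactor matrix of ${\rm D}^2\theta$, for a convex function $\theta$ that is homogeneous of degree one about $P$. The {\em determinantal mass} $\Dm(A;P)$ is the area of the subdifferential $\partial\theta(P)$. We need the two-dimensional case of the following result of \cite{Ser_HS}, restated in \cite[Theorem 4.1]{Ser_bdd}.

\begin{thm}[Serre]\label{th:CI}
Let $A$ be a positive semi-definite symmetric tensor over $\R^2$, such that $A$ and $\Div A$ are finite measures. If $P_1,\ldots,P_q$ are distinct points as above, then
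$$\sum_{j=1}^q\Dm(A;P_j)\le C\,\|\Div A\|_{\cal M}^2.$$
\end{thm}

\begin{prop}\label{p:plan}
Let $\zeta=(\zeta^1,\zeta^2):G\to\R^2$ be continuous and $W^{2,1}$ on each edge. For $j=1,2$ set
$$F_j=\sum_X|R^j_\zeta(X)|+\int_G|\ddot\zeta^j|\,ds.$$
Then
\begin{equation}\label{eq:plan}
\sum_{X:\,R_\zeta(X)=0}w_\zeta(X)\le C\,F_1F_2.
\end{equation}
\end{prop}

\bepr
Let $\cal X$ be the set of vertices in the sum. We first simplify $\zeta$, without changing the vectors $\zeta_h$ at these vertices and without increasing $F_1$ or $F_2$.

On each edge and for each $j$, replace the positive part of the measure $\ddot\zeta^jds$ by a Dirac mass with the same weight, placed at its barycentre. Do the same with the negative part. The moments of order zero and one are preserved, hence so are the values and the derivatives of $\zeta$ at both extremities of the edge. Now $\zeta$ is piecewise affine, and we declare its corners to be vertices.

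Next, at each vertex with $R_\zeta(X)\ne0$, attach a new edge $s\mapsto\zeta(X)-sR_\zeta(X)$. This balances $X$ and transfers the resultant to the other extremity. We choose the length of the new edge so that this extremity is not mapped into $\zeta({\cal X})$. By (\ref{eq:div}), the tensor $A=A_\zeta$ satisfies $\|\Div A\|_{\cal M}\le F_1+F_2$.

Near a point $P\in\zeta({\cal X})$, the tensor is a sum of terms $|a|^{-1}a\otimes a\,d{\cal H}^1$, carried by half-lines $P+\R_+a$ whose vectors $a$ add up to zero. It is thus Divergence-free and homogeneous. The function $\theta$ is piecewise linear, and its gradient jumps by $a^\perp$ across each half-line. Therefore $\Dm(A;P)$ is the area of the convex polygon whose sides are the vectors $a$, arranged in cyclic order.

Likewise, the vectors $\zeta_h$ at a vertex $X\in\cal X$ are the sides of a convex polygon $\Pi(X)$. A convex polygon having $a$ and $\tilde a$ among its sides contains a triangle of base $a$ and area at least $\frac12|a\wedge\tilde a|$. Hence $\Pi(X)$ has area at least $\frac12w_\zeta(X)$. The polygon at $P$ is the Minkowski sum of the polygons $\Pi(X)$ with $X\in{\cal X}$ and $\zeta(X)=P$, and possibly of other convex sets. Area being superadditive under Minkowski sums, Theorem \ref{th:CI} gives
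$$\sum_{X\in\cal X}w_\zeta(X)\le2\sum_P\Dm(A;P)\le C(F_1+F_2)^2.$$
Apply this to $(\zeta^1,\lambda\zeta^2)$ with $\lambda>0$. The left-hand side of (\ref{eq:plan}) is then at most $C(F_1+\lambda F_2)^2/\lambda$, and the infimum over $\lambda$ is $4CF_1F_2$.
\enpr

\begin{rque}
The case of Theorem \ref{th:CI} used above can be checked by hand with Maxwell's reciprocal figure. Prolong the added edges into half-lines. The tensor becomes Divergence-free in $\R^2$, so $\theta$ is a globally defined convex function. The polygons $\partial\theta(P)$ have disjoint interiors. They lie in the convex polygon whose sides are the rotated resultants, and the latter has area at most $F_1F_2/4$.
\end{rque}

In $\R^n$ we have $|u\wedge\tilde u|\le\sum_{i<j}|u^i\tilde u^j-u^j\tilde u^i|$. Pushing forward by the projections onto the coordinate planes, we obtain

\begin{cor}\label{c:global}
For $\zeta:G\to\R^n$ continuous and $W^{2,1}$ on each edge,
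$$\sum_{X:\,R_\zeta(X)=0}w_\zeta(X)\le Cn^2\Big(\sum_X|R_\zeta(X)|+\int_G|\ddot\zeta|\,ds\Big)^2.$$
\end{cor}

\section{Counting the nodes}\label{s:count}

In order to treat flat and curved spaces at once, we allow the edges to bend. A {\em curved net} is a continuous map $\gamma$ from a graph into $\R^n$, of class $C^2$ and of unit speed on each edge, such that
\begin{equation}\label{eq:H}\tag{H}
|\ddot\gamma(s)|\le1,\qquad|\ddot\gamma(s)-\ddot\gamma(\tilde s)|\le|\gamma(s)-\gamma(\tilde s)|+|\dot\gamma(s)-\dot\gamma(\tilde s)|.
\end{equation}
Here $s$ and $\tilde s$ are arbitrary points on arbitrary edges, oriented in either way. The nodes and the numbers $b,I,L$ are defined as before.

\begin{thm}\label{th:curved}
Let $m\ge2$ be an integer. A curved net in $\R^n$ with $n\le m$ and $b+I+L\le m$ has at most $m^{Cm}$ nodes.
\end{thm}

\subsection{Bundles}

Fix a unit vector $e$, and use orthonormal coordinates $x=(t,y)$ with $t=x\cdot e$. We call $t$ the time. A unit vector with $u^0:=u\cdot e>0$ is written $u=u^0(1,v)$, where $v\in\R^{n-1}$ is its {\em velocity}. For two unit vectors with $u^0,\tilde u^0\ge\frac12$, we have
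\begin{equation}\label{eq:angle}
\tfrac12|u-\tilde u|\le|u\wedge\tilde u|\le|v-\tilde v|.
\end{equation}
The first inequality holds because their angle is at most $2\pi/3$. The second one follows from $u\wedge\tilde u=\tilde u^0\,u\wedge(0,\tilde v-v)$.

\begin{defin}
Let $J$ be an open interval of length at most one. A {\em bundle} of size $N$ over $J$ is a family of $N$ edge-disjoint paths in a curved net, called {\em strands}, with the following properties.
\begin{itemize}
\item The time maps each strand bijectively onto $J$, and the unit tangent, oriented towards increasing times, satisfies $u^0\ge\frac12$.
\item Every vertex met by a strand is balanced, and all its half-edges belong to strands of the family.
\end{itemize}
\end{defin}

Let $x_i(t)=(t,y_i(t))$ be the position of the $i$-th strand. Denote by $u_i$ its unit tangent, by $v_i=y_i'$ its velocity and by $\kappa_i$ the value of $\ddot\gamma$ along it. We put $z_i=(x_i,u_i)$, and define the {\em spread} $\sigma(t)\ge0$ by
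$$\sigma^2=\sum_{i<j}|z_i-z_j|^2.$$

\begin{lemma}\label{l:spread}
There is a number $\sigma_0\ge0$ such that $c\sigma_0\le\sigma(t)\le\sigma_0$ on $J$. Moreover, summing over the vertices met by the bundle,
\begin{equation}\label{eq:key}
\sum_Xw(X)\le CnN^2\sigma_0.
\end{equation}
\end{lemma}

\bepr
Between the times of the vertices,
$$x_i'=\frac{u_i}{u_i^0},\qquad u_i'=\frac{\kappa_i}{u_i^0},\qquad v_i'=\frac{\kappa_i^\perp-\kappa_i^0v_i}{(u_i^0)^2},$$
where $\kappa_i=(\kappa_i^0,\kappa_i^\perp)$. By (\ref{eq:H}) and $u_i^0\ge\frac12$, this implies
\begin{equation}\label{eq:lip}
|z_i'-z_j'|+|v_i-v_j|+|v_i'-v_j'|\le C|z_i-z_j|.
\end{equation}
At a vertex, the balance says that the incoming and the outgoing tangents have the same sum. Hence $\sum_iu_i$ is continuous on $J$. The vectors $u_i$ have unit length, so that
$$\sum_{i<j}|u_i-u_j|^2=N^2-\Big|\sum_iu_i\Big|^2$$
is continuous too. Thus $\sigma^2$ is continuous on $J$, and satisfies $|(\sigma^2)'|\le C\sigma^2$ except at finitely many times. The first claim follows from Gronwall's lemma, with $\sigma_0=\sup_J\sigma$.

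Consider now the mean velocity
$$\bar v=\frac{\sum_ju_j^0v_j}{\sum_ju_j^0}.$$
It is a function of $\sum_ju_j$, hence continuous and piecewise $C^1$. We have
$$\bar v'=\frac{\sum_ju_j^0v_j'+\sum_j(u_j^0)'(v_j-\bar v)}{\sum_ju_j^0}.$$
With (\ref{eq:lip}), we infer for every $i$
\begin{equation}\label{eq:mean}
|v_i-\bar v|+|v_i'-\bar v'|\le C\sigma_0.
\end{equation}

Let $\bar y$ be a primitive of $\bar v$. For $1\le\alpha\le n-1$, we push the bundle forward by the shear
$$\phi(t,y)=\big(t,\,y^\alpha-\bar y^\alpha(t)\big),$$
which is of class $C^{1,1}$. More precisely, let $G$ be the part of the bundle over a compact subinterval of $J$ whose interior contains the times of all its vertices, and let $\zeta=\phi\circ\gamma$ on $G$. Along the $i$-th strand,
$$\dot\zeta=u_i^0\big(1,\,v_i^\alpha-\bar v^\alpha\big),\qquad\ddot\zeta=\big(\kappa_i^0,\ \kappa_i^0(v_i^\alpha-\bar v^\alpha)+(u_i^0)^2(v_i^\alpha-\bar v^\alpha)'\big).$$
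The only unbalanced vertices of $\zeta$ are the $2N$ extremities, and each strand has length at most two. By (\ref{eq:mean}),
$$F_1\le CN,\qquad F_2\le CN\sigma_0.$$
Two half-edges at a vertex, with velocities $v$ and $\tilde v$, give
$$|\zeta_h\wedge\zeta_{\tilde h}|=u^0\tilde u^0|v^\alpha-\tilde v^\alpha|\ge\tfrac14|v^\alpha-\tilde v^\alpha|.$$
We apply Proposition \ref{p:plan}, sum over $\alpha$ and use the second inequality in (\ref{eq:angle}). This yields (\ref{eq:key}).
\enpr

\begin{prop}\label{p:bundle}
A bundle of size $N$ in $\R^n$ contains at most $(CnN^5)^N$ nodes.
\end{prop}

\bepr
Let $\nu(N)$ be the supremum of the number of nodes over all bundles of size at most $N$ in $\R^n$. A balanced vertex of degree two is not a node, so $\nu(1)=0$. Consider a bundle of size $N\ge2$. If $\sigma_0=0$, it has no node by (\ref{eq:key}). Otherwise we introduce on $J$ the measure
$$\mu=\sigma_0\,dt+\sum_Xw(X)\,\delta_{t(X)},$$
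whose mass is at most $CnN^2\sigma_0$. Let $\eta=c_0\sigma_0/N^2$, where the absolute constant $c_0$ is fixed below. By Lemma \ref{l:cut}, we may remove $q\le CnN^4/c_0$ times from $J$ in such a way that each remaining interval $J_1$ satisfies $\mu(J_1)\le\eta$. At each removed time the bundle has at most $N$ nodes.

Fix $J_1$ and a time $\tau\in J_1$ at which there is no vertex. Two of the points $z_i(\tau)$ are at distance at least $\sigma(\tau)/N$. Projecting all the points onto the line through these two, we find a gap of length at least $\sigma(\tau)/N^2$. The strands are thus divided into two non-empty classes, such that
$$|z_i(\tau)-z_j(\tau)|\ge\frac{c\sigma_0}{N^2}$$
whenever $i$ and $j$ belong to different classes.

By (\ref{eq:angle}), a tangent $u_i$ jumps by at most $2w(X)$ at a vertex $X$. Together with (\ref{eq:lip}), this shows that the total variation of $z_i-z_j$ over $J_1$ is at most $C\mu(J_1)\le C\eta$. We choose $c_0$ so small that $|z_i-z_j|>2\eta$ throughout $J_1$, one-sided limits included, for $i$ and $j$ in different classes.

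Two such strands cannot pass through the same vertex $X$ over $J_1$. Indeed, we would have there $x_i=x_j$ and $|u_i-u_j|\le2w(X)\le2\eta$. Each class is therefore a bundle over $J_1$, of size at most $N-1$. We conclude that
$$\nu(N)\le CnN^4\big(N+\nu(N-1)\big),$$
and the claim follows by induction.
\enpr

\subsection{Proof of Theorem \protect\ref{th:curved}}

There is a set of at most $6^n$ unit vectors $e$ such that every unit vector $u$ satisfies $u\cdot e\ge\frac9{10}$ for one of them. It is thus enough to fix $e$ and to count the {\em steep} nodes, namely those having a half-edge with $u^0\ge\frac9{10}$.

Let $\mu$ be the image, under the time $t$, of the following measure on the graph:
$$ds+\sum_{X\ \rm balanced}w(X)\,\delta_X+\sum_{X\ \rm unbalanced}\delta_X.$$
By Corollary \ref{c:global}, its mass is at most $Cm^4$. Put $\eta=1/(1000m)$. By Lemma \ref{l:cut}, we may remove at most $Cm^5$ times from $\R$ so that each remaining interval $J$ satisfies $\mu(J)\le\eta$. By Lemma \ref{l:flux}, there are at most $2m$ steep nodes at each removed time.

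Let $J$ be one of these intervals, over which there is a steep node. We claim that all the steep nodes over $J$ belong to a single bundle of size at most $2m$. Notice that every vertex over $J$ is balanced and has opening at most $\eta$.

\medskip

{\em Step 1: vertices.} Let $X$ be a vertex over $J$, and let $u$ be one of its tangent vectors, with $|u^0|\ge\frac14$. Every other tangent vector at $X$ is within $2w(X)\le2\eta$ of $u$ or of $-u$. Let $p_+$ and $p_-$ be the numbers of vectors of each kind. They all have a time component of modulus at least $\frac15$, so Lemma \ref{l:flux}, applied with $e$ and with $-e$, gives $p_\pm\le5m$. The balance implies
$$|p_+-p_-|\le2\eta(p_++p_-)<1.$$
Hence $X$ has as many half-edges directed to the future as to the past.

\medskip

{\em Step 2: paths.} We orient the tangents so that $u^0\ge0$. Start from a point over $J$ where $u^0\ge\frac25$, and follow the net towards the future, or towards the past. As long as $u^0\ge\frac14$, the time is strictly monotone, and Step 1 allows us to continue through every vertex. The total variation of $u$ along the path is at most its length plus twice the sum of the openings met, thus at most $2\mu(J)\le2\eta$. So $u^0$ never reaches $\frac14$, and the path extends over the whole of $J$. In particular $|J|\le\eta$.

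\medskip

{\em Step 3: a gap in the directions.} Fix a time $\tau\in J$ at which there is no vertex. By Lemma \ref{l:flux}, at most $4m$ points at time $\tau$ have $u^0\ge\frac14$. Since $4m\cdot10\eta<\frac15$, there is a number $\beta\in[\frac35,\frac45]$ such that none of them satisfies $|u^0-\beta|\le5\eta$. By Step 2, no tangent over $J$ satisfies $|u^0-\beta|\le3\eta$.

Let $B$ be the part of the net over $J$ where $u^0>\beta$. Because of the gap, $u^0$ cannot cross the value $\beta$ along an edge over $J$. By Step 1, a vertex with one half-edge in $B$ has all its half-edges in $B$, and we can pair those directed to the past with those directed to the future. This decomposes $B$ into strands over $J$. Their number is at most $m/\beta\le2m$, by Lemma \ref{l:flux}. Thus $B$ is a bundle, and it contains every steep node over $J$. The claim is proved.

\medskip

With Proposition \ref{p:bundle} and $n\le m$, the total number of nodes is at most
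$$6^m\cdot Cm^5\big(2m+(Cm^6)^{2m}\big)\le m^{Cm}.$$
\enpr

\subsection{Proof of Theorems \protect\ref{th:main} and \protect\ref{th:riem}}

A Euclidean geodesic net satisfies (\ref{eq:H}), since $\ddot\gamma=0$. After a dilation we may assume $L\le1$. The convex hull of the edges is a polytope. Each of its extreme points is the image of a vertex at which all tangent vectors point into an open half-space, hence of an unbalanced vertex. So $b\ge2$, and the net lies in an affine subspace of dimension at most $b-1$. Theorem \ref{th:curved} applies in this subspace, with the integer $\lceil b+I\rceil+1\le2(b+I)$. This proves Theorem \ref{th:main}. For the nets defining $V(k)$, we have $b=I\le k$.

For Theorem \ref{th:riem}, embed $M$ isometrically in some $\R^n$ by Nash's theorem \cite{Nash}. Resultants and openings are unchanged. Geodesics satisfy $\ddot\gamma=\kappa(\gamma,\dot\gamma)$, where $\kappa(x,u)$ is the second fundamental form at $x$ evaluated on $(u,u)$. This is a smooth function on the unit tangent bundle, which is a compact submanifold of $\R^{2n}$. It is therefore bounded, and Lipschitz for the Euclidean distance. A dilation by $\lambda\ge1$ replaces it with $\lambda^{-1}\kappa(x/\lambda,u)$. For a large $\lambda$ depending only on $M$, every geodesic net in $M$ becomes a curved net of length $\lambda L$, and Theorem \ref{th:curved} applies.
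\enpr

\section{Nets with exponentially many nodes}\label{s:low}

The construction rests on the following observation. When two almost horizontal strands meet at a point of a transversal edge, the horizontal component of their resultant is of second order in their slopes, and a tiny bending of that edge absorbs it. To first order, the strands then behave like particles whose collisions conserve momentum but not energy. Three such particles can collide as often as there are transversal edges. The pattern is that of inelastic collapse \cite{MY}, run backwards in time. The middle particle supplies new transversal edges, which are used at the next scale.

\subsection{Rigid frames}

A {\em frame} is a geodesic net in the plane $\R^2_{t,y}$ whose vertices are declared either {\em pinned} or {\em free}, the free ones being balanced. As a function of the positions of the free vertices, the length has gradient $(-R(X))_X$. Its Hessian is the quadratic form
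$$Q(\xi)=\sum_{{\rm edges}\ XY}\frac{|u_{XY}\wedge(\xi_Y-\xi_X)|^2}{|Y-X|},$$
where $u_{XY}$ is the unit vector from $X$ to $Y$, and $\xi=0$ at the pinned vertices. We say that a frame is {\em admissible of order $p$} if
\begin{itemize}
\item[(i)] the form $Q$ is positive definite;
\item[(ii)] the vertices are distinct points, and no two edges have a segment in common;
\item[(iii)] no vertex lies on the axis $y=0$, and exactly $p$ edges meet this axis, at distinct points.
\end{itemize}
These conditions persist under small displacements of the vertices. For (ii), notice that two edges are either disjoint, or not parallel, or issue from a common vertex in opposite directions.

\begin{lemma}\label{l:double}
Given an admissible frame of order $p\ge1$, there is an admissible frame of order $2p+1$ with $p$ more free vertices and six more half-edges at pinned vertices. The new free vertices have degree six, and the old ones keep their degrees.
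\end{lemma}

\bepr
Let $t_1<\cdots<t_p$ be the abscissae at which the frame meets the axis. We call {\em rails} the corresponding edges. Choose $t_{-1}<t_0<t_1$ and $t_p<t_{p+1}<t_{p+2}$, and put $Z_i=(t_i,0)$. For $1\le i\le p$, subdivide the $i$-th rail at $Z_i$, and declare $Z_i$ free. The four other points $Z_i$ are pinned. Add the edges
$$Z_iZ_{i+1}\quad(0\le i\le p),\qquad\qquad Z_iZ_{i+2}\quad(-1\le i\le p).$$
Each free $Z_i$ has two new edges to its left, two to its right, and the two halves of its rail. It is thus balanced and of degree six. There are six half-edges at the new pinned vertices. For the moment the new edges overlap along the axis.

\medskip

{\em Step 1: the new form $Q$ is positive definite.} Suppose $Q(\xi)=0$. Then the component of $\xi$ normal to an edge is the same at both its extremities. This remains true for a whole rail, so $\xi$ vanishes at the old vertices by (i). It follows that $\xi_{Z_i}$ is parallel to the $i$-th rail. Along the edges $Z_iZ_{i+1}$ the vertical component of $\xi$ is constant, and it vanishes at $Z_0$. The rails being transversal to the axis, we get $\xi=0$.

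\medskip

{\em Step 2: an oscillating solution of the linearised equations.} For $0\le i\le p+1$, write $t_i=\lambda_it_{i-1}+(1-\lambda_i)t_{i+1}$ with $0<\lambda_i<1$. Define $a_{-1}=a_0=1$ and
$$2a_i=\lambda_ia_{i-1}+(1-\lambda_i)a_{i+1}\qquad(0\le i\le p+1).$$
This reads $(1-\lambda_i)(a_{i+1}-a_i)=a_i+\lambda_i(a_i-a_{i-1})$. By induction, the sequence is non-decreasing, hence positive. Set $h_i=(-1)^ia_i$.

Let $f$ be the piecewise affine interpolant of all the points $(t_i,h_i)$. Let $f_{\rm ev}$ and $f_{\rm od}$ be those of the points with even, respectively odd, index. For $0\le i\le p+1$, the sum $f+f_{\rm ev}+f_{\rm od}$ takes at $t_i$ the value
$$2h_i+\lambda_ih_{i-1}+(1-\lambda_i)h_{i+1}=0.$$
It therefore vanishes on $[t_0,t_{p+1}]$. In particular its slope does not jump at $t_i$, which means
\begin{equation}\label{eq:lin}
\sum_{j\in\{i\pm1,\,i\pm2\}}\frac{h_j-h_i}{|t_j-t_i|}=0\qquad(1\le i\le p).
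\end{equation}

\medskip

{\em Step 3: perturbation.} Move the four new pinned vertices to $(t_i,\epsilon h_i)$, and keep the old pinned vertices fixed. All edges have positive length, so the balance equations are smooth. By Step 1 and the implicit function theorem, for small $\epsilon$ there are positions of the free vertices, depending smoothly on $\epsilon$, at which they are all balanced. Their derivative at $\epsilon=0$ is the unique solution of the linearised equations.

We can exhibit this solution. Keep the old vertices at rest, and let each free $Z_i$ slide along its rail with vertical speed $h_i$. The old edges and the halves of the rails do not rotate. The unit vector from $Z_i$ to $Z_j$ along a new edge has derivative $\big(0,(h_j-h_i)/|t_j-t_i|\big)$. By (\ref{eq:lin}), these derivatives add up to zero at each free $Z_i$, as required. Consequently
$$Z_i(\epsilon)=\big(t_i+O(\epsilon),\ \epsilon h_i+O(\epsilon^2)\big).$$

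\medskip

{\em Step 4: admissibility for small $\epsilon>0$.} Condition (i) holds by continuity, and the vertices are distinct. The points $Z_i(\epsilon)$ lie alternately above and below the axis. Exactly one half of each rail meets the axis, at an abscissa tending to $t_i$. Each edge $Z_iZ_{i+1}$ meets it at an abscissa tending to
$$\frac{a_{i+1}t_i+a_it_{i+1}}{a_i+a_{i+1}}\in(t_i,t_{i+1}).$$
No other edge meets the axis. This gives (iii) with $2p+1$ points.

It remains to exclude common segments. There is none among the old edges and the halves of the rails, because (ii) is stable. A new edge is transversal to the rails and disjoint from the other old edges. Two new edges whose ranges of abscissae overlap are of one of the two following kinds. They may be $Z_iZ_{i+2}$ and $Z_{i+1}Z_{i+3}$, which lie on opposite sides of the axis. Or they may be a short edge $Z_iZ_{i+1}$ and a long edge sharing a vertex with it. A common segment would then force the short edge to lie within the long one. This is impossible, since only the short edge meets the axis.
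\enpr

\subsection{Proof of Theorem \protect\ref{th:low}}

A vertical segment across the axis, with both extremities pinned, is admissible of order one. After $j$ applications of Lemma \ref{l:double}, the order is $2^{j+1}-1$. There are $6j+2$ half-edges at pinned vertices, and the number of free vertices is
$$\sum_{i=0}^{j-1}(2^{i+1}-1)=2^{j+1}-j-2,$$
which is at least $2^j$ for $j\ge2$.

Shorten slightly each half-edge at a pinned vertex, so that it stops at a point belonging to no other edge. Then declare every intersection of edges to be a vertex. By (ii) there are finitely many of them, and they are balanced. We obtain an embedded net with $6j+2$ ends. The former free vertices are distinct points of degree at least six, hence they are nodes.
\enpr

\section{Nets in bounded domains}\label{s:bdry}

We now prove Theorem \ref{th:bdry}. The free boundary condition says that the normal trace of the stress tensor has no tangential part. This is the situation in which the extension by reflection of \cite[Section 2.2]{Ser_bdd} creates no Divergence on the boundary. For a net, the reason is as follows. If $S$ is the orthogonal symmetry in the tangent space of the boundary at a vertex $X$, and if $R(X)$ is normal, then
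\begin{equation}\label{eq:refl}
R(X)+SR(X)=0.
\end{equation}

In the first case, glue the net to its mirror image in the double of $M$, along the boundary vertices. By (\ref{eq:refl}), the result is a net of length $2L$ with $b=I=0$. Every node of the original net is a node of the new one, and Theorem \ref{th:riem} applies.

In the second case, let $d$ be the distance to $\partial U$ and $\pi$ the projection onto $\partial U$. The reflection $\phi(x)=2\pi(x)-x$ is of class $C^2$ on a closed collar $\{d\le\rho\}$, and ${\rm d}\phi=S$ on $\partial U$, see \cite[Section 2.2 and Appendix B]{Ser_bdd}. Since $d$ is $1$-Lipschitz,
$$\int_0^\rho\#\{d\circ\gamma=r\}\,dr\le L.$$
We may thus choose $r\in(0,\rho)$ such that $\{d\circ\gamma=r\}$ contains no vertex and has at most $2L/\rho$ points.

Glue to the graph a copy of its part $\{d\circ\gamma\le r\}$, along the boundary vertices. Let $\zeta$ equal $\gamma$ on the original graph and $\phi\circ\gamma$ on the copy. The boundary vertices are balanced for $\zeta$ by (\ref{eq:refl}), and $w_\zeta=w$ at all the original vertices. The copies of the interior vertices are balanced too. Only the points where the copy was cut may be unbalanced, with resultants of size at most $C_U$. Finally $|\ddot\zeta|\le\|{\rm D}^2\phi\|_\infty$. Hence
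$$\sum_X|R_\zeta(X)|+\int|\ddot\zeta|\,ds\le C_UL,$$
and Corollary \ref{c:global} gives $\sum_Xw(X)\le C_UL^2$.
\enpr

\appendix

\section{Two elementary lemmas}

A {\em germ} is a point of the graph together with a direction along an edge. There are two germs at an interior point of an edge, and one for each half-edge at a vertex. Each germ has a unit tangent vector $u$.

\begin{lemma}\label{l:flux}
Let $\gamma$ be a curved net, $e$ a unit vector and $\tau\in\R$. The germs issued from the points where $\gamma\cdot e=\tau$, and such that $u\cdot e>0$, satisfy
$$\sum u\cdot e\le I+L.$$
\end{lemma}

\bepr
Let $\varphi$ be smooth and non-decreasing, equal to $0$ on $(-\infty,\tau]$ and to $1$ on $[\tau+\epsilon,+\infty)$. Formula (\ref{eq:div}) with $Y(x)=\varphi(x\cdot e)e$ gives
$$\int_G\varphi'(\gamma\cdot e)\,(\dot\gamma\cdot e)^2\,ds\le I+L.$$
The integrand is non-negative. Given finitely many germs as in the statement, the arcs that they initiate in the slab $\tau<x\cdot e<\tau+\epsilon$ are disjoint in the graph when $\epsilon$ is small. The contribution of each arc tends to $u\cdot e$ as $\epsilon\to0$.
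\enpr

\begin{lemma}\label{l:cut}
Let $\mu$ be a finite positive measure on an open interval $J$, and let $\eta>0$. One can remove at most $\mu(J)/\eta$ points from $J$ so that each remaining open interval has measure at most $\eta$.
\end{lemma}

\bepr
Start from $t_0=\inf J$. As long as $\mu((t_j,\sup J))>\eta$, define
$$t_{j+1}=\sup\{t>t_j\,:\,\mu((t_j,t))\le\eta\}\in J.$$
Then $\mu((t_j,t_{j+1}))\le\eta\le\mu((t_j,t_{j+1}])$. The intervals $(t_j,t_{j+1}]$ are disjoint, so the process stops after at most $\mu(J)/\eta$ steps.
\enpr

\begin{thebibliography}{00}

\bibitem{AA} W. K. Allard, F. J. Almgren. The structure of stationary one dimensional varifolds with positive density. {\em Invent. Math.}, {\bf34} (1976), pp 83--97.

\bibitem{BFK} D. Burago, S. Ferleger, A. Kononenko. Uniform estimates on the number of collisions in semi-dispersing billiards. {\em Ann. of Math.}, {\bf147} (1998), pp 695--708.

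\bibitem{BI} D. Burago, S. Ivanov. Examples of exponentially many collisions in a hard ball system. {\em Ergodic Theory Dynam. Systems}, {\bf41} (2021), pp 2754--2769.

\bibitem{Bur} K. Burdzy. An improved upper bound on the number of billiard ball collisions. {\em Comm. Math. Phys.}, {\bf391} (2022), pp 107--117.

\bibitem{Gro} M. Gromov. Singularities, expanders and topology of maps. Part 1: Homology versus volume in the spaces of cycles. {\em Geom. Funct. Anal.}, {\bf19} (2009), pp 743--841.

\bibitem{MY} S. McNamara, W. R. Young. Inelastic collapse and clumping in a one-dimensional granular medium. {\em Phys. Fluids A}, {\bf4} (1992), pp 496--504.

\bibitem{Mem} Y. Memarian. On the maximum number of vertices of critically embedded graphs. Preprint, arXiv (2009).

\bibitem{NP} A. Nabutovsky, F. Parsch. Geodesic nets: some examples and open problems. {\em Exp. Math.}, {\bf32} (2023), pp 1--25.

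\bibitem{Nash} J. Nash. The imbedding problem for Riemannian manifolds. {\em Ann. of Math.}, {\bf63} (1956), pp 20--63.

\bibitem{Par} F. Parsch. Geodesic nets with three boundary vertices. {\em J. Differential Geom.}, {\bf118} (2021).

\bibitem{Ser_DPT} D. Serre. Divergence-free positive symmetric tensors and fluid dynamics. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, {\bf35} (2018), pp 1209--1234.

\bibitem{Ser_HS} D. Serre. Hard spheres dynamics: Weak {\em vs} strong collisions. {\em Arch. Rat. Mech. Anal.}, {\bf240} (2021), pp 243--264.

\bibitem{Ser_bdd} D. Serre. Compensated Integrability in bounded domains; Applications to gases. Preprint, arXiv:2409.12511 (2024).

\bibitem{Vas} L. N. Vaserstein. On systems of particles with finite-range and/or repulsive interactions. {\em Comm. Math. Phys.}, {\bf69} (1979), pp 31--56.

\end{thebibliography}
\end{document}
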